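# RCD SPACES, TWISTED PRODUCTS, AND THE DE RHAM–HODGE THEOREM FOR ONE-FORMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Poincaré lemma for 1-forms on every RCD(K,N) space with N finite, collapsed or not. It follows that on a compact space of this kind the kernel of the Hodge Laplacian on 1-forms is isomorphic to the first real cohomology group. The proof uses a Gaffney–Friedrichs inequality that holds uniformly along a degenerating family of twisted products. The corresponding statement for 2-forms is false.

## 1. Introduction

Let $(X,\rho,m)$ be an $\mathrm{RCD}(K,N)$ space, with $N<\infty$. We assume that $m$ has full support and that $X$ is not a point. Examples include Alexandrov spaces, and limits of Riemannian manifolds of a fixed dimension with Ricci curvature bounded below. Gigli [G1] constructed differential forms, a de Rham complex and a Hodge Laplacian on such spaces. Our purpose is to show that in degree one this complex computes the ordinary cohomology of $X$.

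On 1-forms, let $d$ be the $L^2$-closure of the operator
$$
\sum f_i\,dg_i\mapsto\sum df_i\wedge dg_i,\qquad f_i,g_i\in \mathrm{Lip}_c(X).
$$
Let $\delta=-\operatorname{div}$ be the adjoint of the differential on $W^{1,2}(X)$. The form domain and the kernel of the Hodge Laplacian on 1-forms are
$$
\mathcal G(X)=\mathcal D(d)\cap\mathcal D(\delta),\qquad
\mathcal H(X)=\{\omega\in\mathcal G(X):d\omega=0,\ \delta\omega=0\}.
\tag{1.1}
$$
Lemma 2.1 shows that these agree with the definitions in [G1]. For $U\subset X$ open, the closed 1-forms on $U$ make up the space
$$
Z(U)=\{\omega\in L^2_{\rm loc}(U):\ \eta\omega\in\mathcal D(d),\ d(\eta\omega)=d\eta\wedge\omega,\ \ \forall\,\eta\in\mathrm{Lip}_c(U)\}.
\tag{1.2}
$$
We will prove that
$$
\omega\in Z(U)\Longrightarrow \text{near each point of }U,\ \ \omega=df\ \text{ with } f\in W^{1,2}_{\rm loc},
\tag{1.3}
$$
and deduce that, for compact $X$,
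$$
\mathcal H(X)\cong H^1(X;\mathbb R).
\tag{1.4}
$$

A partition of unity gives an injection of $H^1(X;\mathbb R)$ into $\mathcal H(X)$. The difficulty is that singularities might create additional harmonic forms. Without the curvature hypothesis, one singular point is enough to do so.

**Example.** Give the closed unit disk in $\mathbb R^2$ the measure $|x|^4dx$. This space is contractible and doubling, and supports a Poincaré inequality. The angular form $d\theta$ is square integrable and orthogonal to all differentials. If $\chi_\varepsilon$ cuts off an $\varepsilon$-neighborhood of the origin, then $\|d\chi_\varepsilon\wedge d\theta\|_{L^2}=O(\varepsilon)$. Thus $d\theta$ belongs to $\mathcal H$, and both (1.3) and (1.4) fail.

As far as we know, (1.3) and (1.4) have been open since [G1], and the two sides of (1.4) have been studied separately. For instance, flat tori are characterized by means of the left side in [GR], and by means of the right side in [MMP]. Honda and Mondino [HM] obtained (1.4) for the orbifolds that arise as noncollapsed limits of 4-manifolds with bounded Ricci curvature. Lott [L] identified the kernel of a form Laplacian on an Alexandrov space under a local bi-Lipschitz hypothesis. The bi-Lipschitz charts of the recent preprint [O] give (1.3) near regular points of noncollapsed spaces, but the example shows that this does not settle the matter at singular points. A collapsed space need not have any open subset that is a manifold [HNW].

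One step of our argument resembles an idea of Mitrea, Taylor and Vasy [MTV]. They use the fact that the Gaffney–Friedrichs inequality needs only a one-sided curvature bound, and hence holds uniformly along a family of domains that develops corners. When $X$ is the closure of a bounded convex domain in $\mathbb R^n$, $\mathcal G(X)$ is their space $X^1_A$.

We work with a different family. A bounded form $\omega\in\mathcal H(X)$ defines a twisted metric on $X\times\mathbb R$, by the classical Kaluza–Klein construction. The metrics attached to $\lambda\omega$ move arbitrarily far from the product metric as $\lambda\to\infty$. Nevertheless, the terms containing $\lambda$ cancel in the Gaffney–Friedrichs identity, so all these spaces have the same lower curvature bound. From this we deduce that $\lambda\omega$ is, locally, within a distance independent of $\lambda$ of an exact form. Dividing by $\lambda$ gives (1.3).

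In §2 we collect results on RCD spaces and their 1-forms, and prove a localization lemma. In §3 we introduce the twisted products and establish the uniform curvature bound. In §4 we prove (1.3) and (1.4), give two consequences, and show that (1.4) has no analogue in degree two.

## 2. The Hodge Laplacian on RCD spaces

Write $\Gamma(f,g)=\langle df,dg\rangle$ and $\Gamma(f)=|df|^2$. Let $\Delta\le0$ be the Laplacian and $P_t=e^{t\Delta}$. The $\mathrm{RCD}(K,N)$ condition requires that $W^{1,2}$ be a Hilbert space, that $m(B_r(x))\le Ce^{Cr^2}$ for some $x$ and $C$, that functions with $|df|\le1$ have 1-Lipschitz representatives, and that
$$
\int\Bigl(\tfrac12\Gamma(f)\Delta\varphi-\varphi\,\Gamma(f,\Delta f)\Bigr)dm
\ge\int\varphi\Bigl(K\Gamma(f)+\frac{(\Delta f)^2}{N}\Bigr)dm .
\tag{2.1}
$$
Here $f,\varphi\in\mathcal D(\Delta)$, $\Delta f\in W^{1,2}$, $\varphi\ge0$, and $\varphi,\Delta\varphi\in L^\infty$. By [EKS] and [AMS], this is the condition denoted $\mathrm{RCD}^*(K,N)$ in several of our references. We use the following known results.

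**(A)** $X$ is proper and geodesic, and satisfies the Bishop–Gromov and local Poincaré inequalities. In particular, an $L^2$-limit of differentials is the differential of a function in $W^{1,2}_{\rm loc}$. For locally Lipschitz $f$, $|df|$ equals the pointwise Lipschitz constant a.e. [C]. Pointed $\mathrm{RCD}(K,N)$ spaces with normalized measures form a compact class under measured Gromov–Hausdorff convergence [GMS]. The condition passes to covering spaces [MW].

**(B)** There is an integer $n\in[1,N]$, the essential dimension, such that $\mathbb R^n$ is the only tangent cone at almost every point [MN], [BS]. Such points are called regular. The cotangent module has rank $n$ [GP]. The essential dimension is lower semicontinuous under the convergence in (A) [Ki].

**(C)** An $\mathrm{RCD}(0,N)$ space containing a line splits along it as $\mathbb R\times X'$, where $X'$ is a point or an $\mathrm{RCD}(0,N-1)$ space [G2]. A noncompact RCD space of essential dimension one is isometric to $\mathbb R$ or $[0,\infty)$ [KL].

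**(D)** One has $\mathrm{Lip}(P_tg)\le e^{-Kt}\mathrm{Lip}(g)$, and $\|dP_tg\|_{L^p}\le C(1+t^{-1/2})\|g\|_{L^p}$ for $p=2,\infty$, with $C=C(K)$ [AGS]. The operator $P_1$ maps $L^1$ into $L^\infty_{\rm loc}$ [JLZ].

**(E)** Suppose $X_j\to X$ as in (A), and $g_j\to g$, $h_j\to h$ strongly in $L^2$. Then, for $t>0$, $\Gamma(P_tg_j,P_th_j)\to\Gamma(P_tg,P_th)$ strongly in $L^1$ [GMS], [AH].

We may decrease $K$ and increase $N$, so we always assume $K\le0$ and $N\ge n+1$.

A test function is a bounded Lipschitz $f\in\mathcal D(\Delta)$ with $\Delta f\in W^{1,2}$. A test form is a finite sum $\sum f_i\,dg_i$ built from test functions. In [G1], $H^{1,2}_d$ denotes the closure of the test forms in the graph norm of $d$, and $H^{1,2}_H$ their closure in the joint graph norm of $d$ and $\delta$. Cutting off, and smoothing by $P_t$, shows that $H^{1,2}_d=\mathcal D(d)$.

**Lemma 2.1.** *We have $\mathcal G(X)=H^{1,2}_H$. This space contains $du$ for each $u\in\mathcal D(\Delta)$, and is a module over the bounded Lipschitz functions.*

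*Proof.* The inclusion $H^{1,2}_H\subset\mathcal G(X)$ and the module property of $\mathcal G(X)$ follow from the Leibniz rules. If $u$ is a test function, multiplication by cutoffs shows that $du\in H^{1,2}_H$. Test functions are dense in $\mathcal D(\Delta)$, so the same holds for all $u\in\mathcal D(\Delta)$.

Given $\alpha\in\mathcal G(X)$, take test forms $\alpha_j\to\alpha$ in $\mathcal D(d)$, and set $u_j=(1-\Delta)^{-1}\delta(\alpha-\alpha_j)$. Then
$$
\|u_j\|_{W^{1,2}}\le\|\alpha-\alpha_j\|_{L^2},\qquad \delta(\alpha_j+du_j)=\delta\alpha-u_j .
$$
Hence the forms $\alpha_j+du_j\in H^{1,2}_H$ converge to $\alpha$ in the joint graph norm. ∎

We next record the Gaffney–Friedrichs inequality on $X$. The statements below are from §§3.4–3.6 of [G1], except for the last term of (2.2), which is due to Han [Ha].

**Proposition 2.2.** *Each $\alpha\in\mathcal G(X)$ has a covariant derivative $\nabla\alpha\in L^2$, and $d\alpha(v,w)=\nabla\alpha(v,w)-\nabla\alpha(w,v)$. For bounded Lipschitz $f$, $\nabla(f\alpha)=df\otimes\alpha+f\nabla\alpha$. If $\alpha_1,\alpha_2\in\mathcal G(X)$ are bounded, then $\langle\alpha_1,\alpha_2\rangle\in W^{1,2}$, with differential $\nabla\alpha_1(\cdot,\alpha_2)+\nabla\alpha_2(\cdot,\alpha_1)$. Moreover,*
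$$
\int\bigl(|d\alpha|^2+|\delta\alpha|^2-|\nabla\alpha|^2\bigr)dm
\ge\int\Bigl(K|\alpha|^2+\frac{(\operatorname{tr}\nabla\alpha-\operatorname{div}\alpha)^2}{N-n}\Bigr)dm .
\tag{2.2}
$$
*Finally, each $\omega\in\mathcal H(X)$ satisfies $|\omega|^2\le e^{-2Kt}P_t(|\omega|^2)$.*

By (D), elements of $\mathcal H(X)$ are therefore locally bounded. We also note that the integrand on the left side of (2.2) equals
$$
(\operatorname{div}\alpha)^2-\operatorname{tr}\bigl((\nabla\alpha)^2\bigr).
\tag{2.3}
$$

The next lemma reduces local questions to global ones.

**Lemma 2.3.** *Let $x\in U$ and $\omega\in Z(U)$. Some open neighborhood $V\Subset U$ of $x$ carries the structure of an $\mathrm{RCD}(K',N+1)$ space $X'$, agreeing with that of $X$ near $x$, for which $\omega|_V\in\mathcal D(d)$ and $d\omega=0$. If $U=X$ and $\omega\in\mathcal H(X)$, then $\omega|_V$ is a bounded element of $\mathcal H(X')$.*

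*Proof.* We use the following case of the time change theorem of Han and Sturm [HS]. Let $w$ be bounded and Lipschitz, with bounded Laplacian. If lengths are multiplied by $e^w$ and the measure by $e^{2w}$, the resulting space is $\mathrm{RCD}(K',N+1)$, provided
$$
K'\le e^{-2w}\bigl(K-(N-1)(N-2)|dw|^2-\Delta w\bigr)\quad\text{a.e.}
\tag{2.4}
$$

By [MN], there is $\chi\in\mathrm{Lip}_c(U)$ with $0\le\chi\le1$, $\chi=1$ near $x$, and $\Delta\chi\in L^\infty$. Put $\chi_\varepsilon=\varepsilon+(1-\varepsilon)\chi$ and $w=-\log\chi_\varepsilon$. Then
$$
e^{-2w}|dw|^2=|d\chi_\varepsilon|^2,\qquad
e^{-2w}\Delta w=|d\chi_\varepsilon|^2-\chi_\varepsilon\Delta\chi_\varepsilon .
$$
We thus obtain spaces $X_\varepsilon$ satisfying $\mathrm{RCD}(K',N+1)$, with $K'$ independent of $\varepsilon$.

Let $V$ be the component of $\{\chi>0\}$ containing $x$. Define $X'$ by multiplying lengths in $V$ by $\chi^{-1}$ and setting $m'=\chi^{-2}m$. The functions $\log\chi_\varepsilon$ on $X_\varepsilon$ and $\log\chi$ on $X'$ have Lipschitz constant at most $\mathrm{Lip}(\chi)$. Hence, for fixed $R$ and small $\varepsilon$, the balls of radius $R$ about $x$ in all these spaces lie in one compact subset of $V$. On that set $\chi_\varepsilon/\chi\to1$ uniformly. So $X'$ is complete and is the pointed limit of $X_\varepsilon$. By (A), it is $\mathrm{RCD}(K',N+1)$.

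The two structures on $V$ have the same locally Lipschitz functions and locally comparable norms, so they define the same space $Z(V)$. For 1-forms,
$$
|\alpha|'=\chi|\alpha|,\qquad \langle\alpha_1,\alpha_2\rangle'\,dm'=\langle\alpha_1,\alpha_2\rangle\,dm .
\tag{2.5}
$$
Thus $\omega\in L^2(X')$. Take 1-Lipschitz cutoffs $\eta_R$ on $X'$, equal to 1 on $B_R(x)$. Then $\eta_R\omega\to\omega$ and $d\eta_R\wedge\omega\to0$ in $L^2(X')$, which proves the first assertion. The second follows from (2.5), since an element of $\mathcal H(X)$ is bounded on $V$ and orthogonal to $d\,\mathrm{Lip}_c(V)$. ∎

## 3. Twisted products

Throughout this section $\omega$ is a bounded element of $\mathcal H(X)$. Then $\operatorname{div}\omega=0$, and $\nabla\omega$ is symmetric.

We first work on $X\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with the measure $dm\,ds$. A prime now denotes $\partial/\partial s$. The product is an RCD space, whose Sobolev space $\mathcal V$ consists of those $F\in L^2$ with $dF,F'\in L^2$ [AGS]. Here $d$ acts in the $X$ variable. Set
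$$
DF=dF+F'\omega,\qquad \mathbf DF=(DF,F'),\qquad
\Gamma_\omega(F_1,F_2)=\langle\mathbf DF_1,\mathbf DF_2\rangle .
\tag{3.1}
$$
Thus $\mathbf DF$ takes values in $T^*X\oplus\mathbb R$, which has rank $n+1$. On a smooth manifold $(X,g)$, this corresponds to the metric $g+(ds-\omega)^2$.

Since $\omega$ is bounded, $\Gamma_\omega(F)$ is pointwise comparable to $|dF|^2+|F'|^2$. Hence $\int\Gamma_\omega(F)$ is a strongly local Dirichlet form with domain $\mathcal V$. Let $L$ be its generator.

Call $W=(\alpha,\beta)$ *admissible* if $\alpha$ and $\beta$ are real trigonometric polynomials in $s$, with coefficients in $\mathcal G(X)\cap L^\infty$ and $W^{1,2}(X)\cap L^\infty$, respectively. For such $W$, define
$$
\mathbf DW=\begin{pmatrix}\nabla\alpha+\omega\otimes\alpha'&D\beta\\ \alpha'&\beta'\end{pmatrix},
\qquad
\operatorname{Div}W=\operatorname{div}\alpha+\langle\omega,\alpha'\rangle+\beta' .
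\tag{3.2}
$$
The row index is the direction of differentiation. We have $\int\langle\mathbf DF,W\rangle=-\int F\operatorname{Div}W$ for $F\in\mathcal V$.

The following is the uniform Gaffney–Friedrichs inequality. Its constants do not involve $\omega$.

**Proposition 3.1.** *For admissible $W$,*
$$
\int\limits_{X\times\mathbb T}\Bigl((\operatorname{Div}W)^2-\operatorname{tr}\bigl((\mathbf DW)^2\bigr)\Bigr)
\ge\int\limits_{X\times\mathbb T}\Bigl(K|W|^2+\frac{(\operatorname{tr}\mathbf DW-\operatorname{Div}W)^2}{N-n}\Bigr).
\tag{3.3}
$$

*Proof.* When we expand the integrand on the left, the terms $\langle\omega,\alpha'\rangle^2$ and $(\beta')^2$ cancel. What remains is (2.3) plus $2I_1+2I_2$, where
$$
\begin{aligned}
I_1&=\langle\omega,\alpha'\rangle\operatorname{div}\alpha-\nabla\alpha(\alpha',\omega),\\
I_2&=\beta'\bigl(\operatorname{div}\alpha+\langle\omega,\alpha'\rangle\bigr)-\langle D\beta,\alpha'\rangle .
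\end{aligned}
$$
For fixed $s$, integration by parts on $X$ gives
$$
\begin{aligned}
\int_X I_1\,dm
&=-\int_X\bigl(\nabla\omega(\alpha,\alpha')+\nabla\alpha'(\alpha,\omega)+\nabla\alpha(\alpha',\omega)\bigr)dm\\
&=-\frac{d}{ds}\int_X\Bigl(\tfrac12\nabla\omega(\alpha,\alpha)+\nabla\alpha(\alpha,\omega)\Bigr)dm .
\end{aligned}
\tag{3.4}
$$
The second equality uses the symmetry of $\nabla\omega$. So $I_1$ has integral zero over $X\times\mathbb T$. So does $I_2$, because
$$
\int\beta'\operatorname{Div}(\alpha,0)=-\int\langle D\beta',\alpha\rangle=\int\langle D\beta,\alpha'\rangle .
$$

Now apply (2.2) for each $s$. Since $\operatorname{tr}\mathbf DW-\operatorname{Div}W=\operatorname{tr}\nabla\alpha-\operatorname{div}\alpha$ and $K|\alpha|^2\ge K|W|^2$, we obtain (3.3). ∎

To use this inequality we need enough functions with admissible gradient. Let $\mathcal A$ consist of the real trigonometric polynomials $F$ whose coefficients are bounded Lipschitz elements of $\mathcal D(\Delta)$, and for which $LF\in\mathcal V\cap L^\infty$.

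**Lemma 3.2.** *$\mathcal A$ is dense in $\{F\in\mathcal D(L):LF\in\mathcal V\}$, for the norm $\|F\|_{\mathcal V}+\|LF\|_{\mathcal V}$.*

*Proof.* Translations in $s$ preserve the Dirichlet form, so Fourier partial sums converge in this norm. It suffices to treat one mode $f(x)e^{iks}$ and then take real parts. On this mode $L$ acts as
$$
L_k=\Delta+B_k,\qquad B_kf=2ik\langle\omega,df\rangle-k^2(1+|\omega|^2)f,
$$
with domain $\mathcal D(\Delta)$.

By (D), for large $\mu$ the operator $B_k(\mu-\Delta)^{-1}$ has norm at most $1/2$ on $L^2\cap L^\infty$. Let $g\in W^{1,2}\cap L^\infty$ and $f=(\mu-L_k)^{-1}g$. A Neumann series gives $f\in(\mu-\Delta)^{-1}(L^2\cap L^\infty)$, so $f$ is bounded and Lipschitz. Also $L_kf=\mu f-g\in W^{1,2}\cap L^\infty$.

Such $g$ are dense in $W^{1,2}$, and $(\mu-L_k)^{-1}$ is bounded on $W^{1,2}$. The lemma follows. ∎

Let $\rho_\omega$ be the intrinsic distance of our Dirichlet form:
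$$
\rho_\omega(z_1,z_2)=\sup\{F(z_1)-F(z_2):\ F\in\mathcal V\text{ continuous},\ \Gamma_\omega(F)\le1\}.
$$

**Proposition 3.3.** *The space $(X\times\mathbb T,\rho_\omega,dm\,ds)$ is $\mathrm{RCD}(K,N+1)$. Its Sobolev space is $\mathcal V$, and the squared norm of the differential of $F$ is $\Gamma_\omega(F)$.*

*Proof.* We first verify the Bochner inequality. Let $F\in\mathcal A$. By Lemma 2.1, $G=\mathbf DF$ is admissible, and $\operatorname{Div}G=LF$. The matrix $H=\mathbf DG$ is symmetric. Indeed, both off-diagonal blocks equal $dF'+F''\omega$, and the upper left block is
$$
\nabla dF+F'\nabla\omega+dF'\otimes\omega+\omega\otimes dF'+F''\omega\otimes\omega .
$$
By Proposition 2.2, $|G|^2\in\mathcal V$ and $\mathbf D|G|^2=2H(\cdot,G)$.

Let $\psi$ be a real trigonometric polynomial with bounded Lipschitz coefficients. Put $W=\psi G$ and $\varphi=\psi^2$. Then
$$
\mathbf DW=\mathbf D\psi\otimes G+\psi H,\qquad
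\operatorname{Div}W=\langle\mathbf D\psi,G\rangle+\psi LF .
$$
Substitute these into (3.3), and use
$$
|H|^2+\frac{(\operatorname{tr}H-LF)^2}{N-n}
\ge\frac{(\operatorname{tr}H)^2}{n+1}+\frac{(\operatorname{tr}H-LF)^2}{N-n}
\ge\frac{(LF)^2}{N+1}.
$$
The result is
$$
\int\Bigl(\varphi(LF)^2+LF\,\Gamma_\omega(\varphi,F)-\tfrac12\Gamma_\omega(\varphi,|G|^2)\Bigr)
\ge\int\varphi\Bigl(K|G|^2+\frac{(LF)^2}{N+1}\Bigr).
\tag{3.5}
$$

In (3.5), the coefficient of $\mathbf D\varphi$ is in $L^2$, and the coefficients of $\varphi$ are in $L^1\cap L^2$. Given $0\le\varphi\in\mathrm{Lip}_c(X\times\mathbb T)$, take for $\psi$ the Fejér means of $(\varphi+\varepsilon)^{1/2}$, pass to the limit, and let $\varepsilon\to0$. This proves (3.5) for such $\varphi$, and by density for all nonnegative $\varphi\in\mathcal V$.

If moreover $\varphi\in\mathcal D(L)$ and $\varphi,L\varphi\in L^\infty$, the left side of (3.5) equals
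$$
\int\Bigl(\tfrac12\Gamma_\omega(F)L\varphi-\varphi\,\Gamma_\omega(F,LF)\Bigr).
$$
Both sides are now continuous in $F$ for the norm of Lemma 3.2. Hence $L$ satisfies (2.1), with parameters $K$ and $N+1$.

We next invoke the main theorem of [AGS]. It concerns a strongly local symmetric Dirichlet form with a mass preserving semigroup. Suppose that the intrinsic distance is complete and induces the topology, that balls have finite measure, that functions with $\Gamma\le1$ have continuous representatives, and that (2.1) holds with $N=\infty$. The theorem states that the intrinsic distance then defines an $\mathrm{RCD}(K,\infty)$ space whose canonical Dirichlet form is the given one.

Here $\Gamma_\omega$ is comparable to its counterpart on the product, so $\rho_\omega$ is bi-Lipschitz equivalent to the product distance. In particular volumes grow at most exponentially, which implies preservation of mass. The hypotheses on completeness, topology and continuity are inherited from the product. So the theorem applies, and the dimensional inequality proved above gives $\mathrm{RCD}(K,N+1)$. ∎

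We define the *twisted product* $Y_\omega$ to be the covering space $X\times\mathbb R$, with the lifted measure and length metric, again denoted $\rho_\omega$. By (A), (B) and (3.1), it is an $\mathrm{RCD}(K,N+1)$ space of essential dimension $n+1$. Write
$$
\pi(x,s)=x,\qquad \tau_t(x,s)=(x,s+t).
$$

**Lemma 3.4.** *Each $\tau_t$ is a measure preserving isometry of $Y_\omega$, and*
$$
(1+\|\omega\|_{L^\infty}^2)^{-1/2}|t|\le\rho_\omega(z,\tau_tz)\le|t| .
\tag{3.6}
$$
*The map $\pi$ is a submetry: for all $z\in Y_\omega$ and $x\in X$, the distance from $z$ to $\pi^{-1}(x)$ is attained and equals $\rho(\pi z,x)$.*

*Proof.* The first assertion follows from the invariance of (3.1). The upper bound in (3.6) follows from $|F'|^2\le\Gamma_\omega(F)$, and the lower bound from $\Gamma_\omega(s)=1+|\omega|^2$.

A function $u$ of $x$ alone has $\Gamma_\omega(u)=|du|^2$. So it is 1-Lipschitz on $Y_\omega$ if and only if it is 1-Lipschitz on $X$. Applying this to $\rho(\cdot,x)$ and to the distance from $\pi^{-1}(x)$ shows that these two functions agree. The distance is attained since $Y_\omega$ is proper. ∎

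## 4. The Poincaré lemma on RCD spaces

Here is our main result.

**Theorem 4.1.** *Let $X$ be an $\mathrm{RCD}(K,N)$ space with $N<\infty$, let $U\subset X$ be open, and let $\omega\in Z(U)$. Then every point of $U$ has a neighborhood on which $\omega=df$, with $f\in W^{1,2}_{\rm loc}$.*

**Corollary 4.2.** *For every open $U\subset X$,*
$$
Z(U)/dW^{1,2}_{\rm loc}(U)\cong H^1(U;\mathbb R).
\tag{4.1}
$$
*If $X$ is compact, then $\mathcal H(X)\cong H^1(X;\mathbb R)$. In particular, the first de Rham cohomology group of [G1] is then a topological invariant.*

*Proof.* By partitions of unity, $U\mapsto Z(U)$ is a sheaf. It contains $dW^{1,2}_{\rm loc}$, since Lipschitz functions are dense in $W^{1,2}$. By Theorem 4.1, the sequence of sheaves
$$
0\to\mathbb R\to W^{1,2}_{\rm loc}\to Z\to0
$$
is exact. The middle sheaf is fine, which gives (4.1) for Čech cohomology.

By Wang's theorem [W], for each $x$ and $R$ there is $r$ such that loops in $B_r(x)$ contract in $B_R(x)$. Hence, on each component of $U$, both the Čech and the singular group equal $\mathrm{Hom}(\pi_1,\mathbb R)$.

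If $X$ is compact, $dW^{1,2}(X)$ is closed in $L^2$, and its orthogonal complement in $Z(X)$ is $\mathcal H(X)$. ∎

**Corollary 4.3.** *Let $X$ be compact.*

*(i) There is a constant $C$ such that*
$$
\|\alpha\|_{L^2}+\|\nabla\alpha\|_{L^2}\le C\bigl(\|d\alpha\|_{L^2}+\|\delta\alpha\|_{L^2}\bigr),\qquad\forall\,\alpha\in\mathcal G(X),
$$
*if and only if $H^1(X;\mathbb R)=0$.*

*(ii) There is $\varepsilon(N)>0$ such that $K(\operatorname{diam}X)^2\ge-\varepsilon(N)$ implies $\dim\mathcal H(X)\le N$.*

*Proof.* The Hodge Laplacian on 1-forms has discrete spectrum [B]. So, by (2.2), the estimate in (i) holds exactly when $\mathcal H(X)=0$. The bound in (ii) is proved in [MMP] for the rank of the abelianized deck group of the universal cover, which equals $\dim H^1(X;\mathbb R)$ by [W]. In both cases Corollary 4.2 completes the proof. ∎

The plan for Theorem 4.1 is to replace the lower bound in (3.6) by one that is independent of $\omega$. We do this first over a regular point, by a blow-up argument. The blow-up has room for only one direction beyond those of $X$, and we show that the flow $\tau_t$ occupies it. Passing group actions to the limit goes back to Fukaya and Yamaguchi [FY], and essential dimension is used to constrain such limits in [SZ]. Volume comparison then carries the bound to all points, and averaging along the fibers produces the primitive.

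**Proposition 4.4.** *Let $x_0\in X$ be regular. There are $r_0,\Lambda>0$ such that, for every bounded $\omega\in\mathcal H(X)$ and every $z\in\pi^{-1}(x_0)$,*
$$
\rho_\omega(z,\tau_tz)\le r_0\Longrightarrow|t|\le\Lambda .
\tag{4.2}
$$

*Proof.* The distance in (4.2) is even in $t$ and does not depend on the choice of $z$ in the fiber. Suppose the assertion is false. Then for each $j$ it fails with $r_0=1/j$ and $\Lambda=1$, for some $\omega_j$.

Let $Y_j$ be $Y_{\omega_j}$ with distance $\rho_j=j\rho_{\omega_j}$, base point $y_j=(x_0,0)$, and normalized measure. Set $\tau^j_t=\tau_{t/j}$. By (3.6), the number
$$
t_j=\max\{t:\rho_j(y_j,\tau^j_ty_j)\le1\}
\tag{4.3}
$$
is finite. By assumption, $t_j\to\infty$.

Along a subsequence, $(Y_j,y_j)$ converges to an $\mathrm{RCD}(0,N+1)$ space $(Y,y)$, of essential dimension at most $n+1$. The maps $(t,z)\mapsto\tau^j_tz$ are 1-Lipschitz in each variable. So we may assume that they converge, locally uniformly, to a one-parameter group $\phi_t$ of isometries of $Y$. We may also assume that the projections converge to a submetry $\pi:Y\to\mathbb R^n$, with $\pi(y)=0$ and $\pi\circ\phi_t=\pi$.

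*Step 1: $Y=\mathbb R^n\times E$, where $\pi$ is the projection and $E$ is a line or a half-line.*

For each $R$ and each coordinate vector $e_i$, choose points over $\pm Re_i$ at distance $R$ from $y$. Since $\pi$ is 1-Lipschitz, geodesics from $y$ to these two points together form a minimizing segment. Letting $R\to\infty$, we get a line $\gamma_i$ through $y$ with $\pi(\gamma_i(t))=te_i$.

The component $\pi_i$ lies between the two Busemann functions of $\gamma_i$, taken with the appropriate signs. By (C), these coincide with the coordinate of the splitting along $\gamma_i$. The other lines lie in $\{\pi_i=0\}$, so we can split successively and obtain $Y=\mathbb R^n\times E$.

By (3.6) and continuity, the fiber through $y_j$ contains points at every distance from $y_j$. Hence $E$ is unbounded. Its essential dimension is at most one, so (C) gives the claim.

*Step 2: the group $\phi_t$ is not trivial.*

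Suppose it is. Let $h^0,\dots,h^n\in\mathrm{Lip}_c(Y)$ agree with the Euclidean coordinates on some nonempty open set. By (A) and (D), we can fix $\varepsilon>0$ so that
$$
\int_Y\det\bigl(\Gamma(P_\varepsilon h^a,P_\varepsilon h^b)\bigr)_{0\le a,b\le n}>0 .
$$
Choose uniformly Lipschitz functions $h^a_j$ on $Y_j$, supported in balls of a fixed radius about $y_j$ and converging uniformly to $h^a$. Set $u^a_j=P_\varepsilon h^a_j$, using the heat flow of $Y_j$. These functions are uniformly Lipschitz by (D). Hence (E) gives
$$
\lim_{j\to\infty}\int_{Y_j}\det\bigl(\Gamma(u^a_j,u^b_j)\bigr)>0 .
\tag{4.4}
$$

Let $T_j=j^{-1}\partial_s$ be the generator of $\tau^j_t$ on $L^2(Y_j)$. It commutes with the heat flow, and $|T_ju|^2\le\Gamma(u)$ on $Y_j$. Writing $T_j^2P_\varepsilon=(T_jP_{\varepsilon/2})^2$, we get $\|T_j^2u^a_j\|_{L^2}\le C$, with $C$ independent of $j$. Taylor's formula then yields, for $t>0$,
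$$
\|T_ju^a_j\|_{L^2}\le\frac1t\,\|h^a_j\circ\tau^j_t-h^a_j\|_{L^2}+Ct .
$$
As $\phi_t$ is the identity, the first term on the right tends to zero for each fixed $t$. Hence $\|T_ju^a_j\|_{L^2}\to0$.

By (3.1), the determinant in (4.4) is the Gram determinant of the $n+1$ vectors
$$
\bigl(j^{-1}Du^a_j,\ T_ju^a_j\bigr)\in T^*X\oplus\mathbb R .
$$
These vectors are uniformly bounded, and $T^*X$ has rank $n$. So the determinant is at most $C\sum_a|T_ju^a_j|^2$. This contradicts (4.4).

*Step 3: conclusion.*

An isometry of $\mathbb R^n\times E$ that preserves each fiber also preserves the nearest point maps between fibers. It therefore acts on the factor $E$ alone. By Step 2, $E=\mathbb R$ and $\phi_t$ is a translation with nonzero speed. In particular, $\phi_t$ is transitive on $\pi^{-1}(0)$.

The points $\tau^j_{2t_j}y_j$ lie over $x_0$, within distance 2 of $y_j$. Along a subsequence they converge to a point of $\pi^{-1}(0)$, which is $\phi_cy$ for some $c\in\mathbb R$. Then
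$$
\rho_j(y_j,\tau^j_{2t_j-c}\,y_j)=\rho_j(\tau^j_cy_j,\tau^j_{2t_j}y_j)\to0 .
$$
By (4.3), $2t_j-c\le t_j$ for large $j$. This contradicts $t_j\to\infty$. ∎

We now remove the assumption that the point is regular.

**Lemma 4.5.** *For every $x\in X$ there is $r>0$ such that, for every bounded $\omega\in\mathcal H(X)$ and every $z\in\pi^{-1}(x)$,*
$$
\rho_\omega(z,\tau_tz)\le r\Longrightarrow|t|<1 .
\tag{4.5}
$$

*Proof.* Take $x_0,r_0,\Lambda$ as in Proposition 4.4, and let
$$
S=\{t:\rho_\omega(z,\tau_tz)\le1\}.
$$
Choose $z_0$ over $x_0$ with $\rho_\omega(z,z_0)=\rho(x,x_0)$. For $t\in S$, the point $\tau_tz_0$ lies in the closed ball of radius $1+2\rho(x,x_0)$ about $z_0$.

By Proposition 3.3 and the Bishop–Gromov inequality, this ball is covered by $J$ balls of radius $r_0/2$, with $J$ independent of $\omega$. By (4.2), $S$ is then covered by $J$ sets of diameter at most $\Lambda$. So its Lebesgue measure is at most $J\Lambda$.

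Fix an integer $q>J\Lambda$ and put $r=1/(2q)$. Suppose $\rho_\omega(z,\tau_tz)\le r$ and $|t|\ge1$. The intervals $(it-\frac12,it+\frac12)$, $1\le i\le q$, are disjoint. By (3.6) and the triangle inequality, they lie in $S$. This is impossible. ∎

**Proposition 4.6.** *Every bounded $\omega\in\mathcal H(X)$ is, near each point, the differential of a Lipschitz function.*

*Proof.* Fix $x\in X$, take $r$ from Lemma 4.5, and put $a=r/5$ and $z=(x,0)$. Let $\psi=(2a-\rho_\omega(z,\cdot))_+$. For $w\in\pi^{-1}(B_a(x))$, set
$$
A(w)=\int_{\mathbb R}\psi(\tau_tw)\,dt,\qquad
b(w)=\frac1{A(w)}\int_{\mathbb R}t\,\psi(\tau_tw)\,dt .
$$
By Lemma 3.4, $t\mapsto\psi(\tau_tw)$ is 1-Lipschitz, has compact support, and exceeds $a$ somewhere. Hence $A(w)\ge a^2$.

Let $w_1,w_2\in\pi^{-1}(B_a(x))$ satisfy $\rho_\omega(w_1,w_2)\le a$. Let $I$ be the set of $t$ for which $\psi(\tau_tw_1)$ or $\psi(\tau_tw_2)$ is nonzero. For $t_1,t_2\in I$ we have $\rho_\omega(\tau_{-t_1}z,\tau_{-t_2}z)\le5a$. So $I$ has diameter at most 1, by (4.5). Moreover, $b(w_1)$ lies in the convex hull of $I$. It follows that
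$$
|b(w_2)-b(w_1)|
=\frac1{A(w_2)}\Bigl|\int_I\bigl(t-b(w_1)\bigr)\bigl(\psi(\tau_tw_2)-\psi(\tau_tw_1)\bigr)dt\Bigr|
\le a^{-2}\rho_\omega(w_1,w_2).
$$
Thus $|\mathbf Db|\le a^{-2}$.

Since $b(\tau_tw)=b(w)-t$, we have $b(\cdot,s)=f-s$ for a locally Lipschitz function $f$ on $B_a(x)$. Then $\mathbf Db=(df-\omega,-1)$, and so
$$
|df-\omega|\le a^{-2}\quad\text{a.e. on }B_a(x).
\tag{4.6}
$$

The radius $a$ does not depend on $\omega$. Apply (4.6) to $\lambda\omega$ and divide by $\lambda$. We obtain functions $f_\lambda$, which we normalize by $f_\lambda(x)=0$, such that
$$
|df_\lambda-\omega|\le a^{-2}\lambda^{-1}\quad\text{a.e. on }B_a(x).
$$
For $\lambda\ge1$ they are uniformly Lipschitz on $B_{a/3}(x)$. A subsequence converges uniformly there as $\lambda\to\infty$. Since the differential is a closed operator, the limit has differential $\omega$. ∎

*Proof of Theorem 4.1.* Fix $x\in U$. By Lemma 2.3, after changing the space away from $x$, we may assume that $\omega\in\mathcal D(d)$ and $d\omega=0$ on all of $X$.

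Write $\omega=\omega_1+\omega_2$, where $\omega_1$ is the orthogonal projection of $\omega$ onto the $L^2$-closure of $dW^{1,2}(X)$. Then $\omega_1\in\mathcal D(d)$ and $d\omega_1=0$. By (A), $\omega_1$ is the differential of a function in $W^{1,2}_{\rm loc}$.

The remainder $\omega_2$ belongs to $\mathcal H(X)$. A second application of Lemma 2.3 makes it a bounded harmonic form on an RCD space that agrees with $X$ near $x$. By Proposition 4.6, it is exact near $x$. ∎

**Remark.** Our operator $d$ is the closure used to define de Rham cohomology in [G1]. That paper also introduces a weak exterior derivative, whose domain $W^{1,2}_d$ may be larger. We do not decide whether the two domains agree.

**Remark.** Corollary 4.2 does not extend to 2-forms, even on noncollapsed spaces. Give $M=S^2\times S^4$ the product metric with $\mathrm{Ric}=5g$. Let $X$ be its spherical suspension, with metric $dr^2+\sin^2r\,g$. This is an $\mathrm{RCD}(6,7)$ space [Ke].

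The pull-back $\sigma$ of the area form of $S^2$ is closed and coclosed away from the two poles. It satisfies $|\sigma|=(\sin r)^{-2}$, while the volume density is $\sin^6r$. So $\sigma\in L^2$, and cutting it off at distance $\varepsilon$ from the poles gives test forms $\sigma_\varepsilon\to\sigma$ with
$$
\|d\sigma_\varepsilon\|_{L^2}^2+\|\delta\sigma_\varepsilon\|_{L^2}^2=O(\varepsilon).
$$
Thus $\sigma$ is a nonzero harmonic 2-form in the sense of [G1], whereas $H^2(X;\mathbb R)\cong H^1(M;\mathbb R)=0$.
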